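# De Rham lifts of mod $p$ local Galois representations for all reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every mod $p$ representation of the Galois group of a $p$-adic field, with values in any possibly disconnected reductive group, has a potentially crystalline lift with regular Hodge–Tate weights. For connected groups the lift can be taken crystalline. There is no restriction on $p$ or on the field. We deduce that the reduced Emerton–Gee stack of every tame group is equidimensional. The proof bounds non-abelian Galois cohomology using complex characters of finite unipotent groups.

## 1. Introduction

Let $F/\mathbb Q_p$ be an extension of degree $d$, with absolute Galois group $\Gamma$, inertia group $I$, and residue field of order $q_F$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformiser $\varpi$ and residue field $k$. We enlarge $\mathcal O$ freely.

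Let $G$ be a smooth affine $\mathcal O$-group with $G^0$ split reductive and $G/G^0$ finite. This includes all $L$-groups and $C$-groups. Write $G'$ for the derived group of $G^0$, and fix a Borel pair $(B,T)$. All representations and cocycles are continuous. A de Rham representation is *regular* if its Hodge–Tate cocharacters are regular.

Does every $\bar\rho:\Gamma\to G(\bar{\mathbb F}_p)$ have a regular de Rham lift? The previous results are as follows.

- Emerton and Gee [EG] constructed crystalline lifts for $\mathrm{GL}_n$. The determinant can be prescribed [BIP].
- Lin [L1] and Aoki [A] treated semisimple representations.
- Lin treated $G_2$ for $p>3$ [L2], and unitary, symplectic and orthogonal (similitude) groups for $p>2$ [L3]. Lee [Le] treated $\mathrm{GSp}_4$.
- Lin [L4] recently developed a computer-assisted approach, with computations for $F_4$ and a criterion for equidimensionality of the Emerton–Gee stack.
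- For arbitrary $G$, Paškūnas and Quast [PQ] constructed lifts to characteristic zero, with no $p$-adic Hodge-theoretic condition.

To my knowledge the general question was open. We answer it.

**Theorem A.** *Let $p$, $F$, $G$ and $\bar\rho:\Gamma\to G(\bar{\mathbb F}_p)$ be arbitrary.*

1. *There is a regular potentially crystalline lift $\rho:\Gamma\to G(\bar{\mathbb Z}_p)$ that maps an open subgroup of $\Gamma$ into a Borel subgroup. One can prescribe $\rho\bmod G'$ to be any de Rham lift of $\bar\rho\bmod G'$.*
2. *If $\bar\rho(I)\subset G^0$, for example if $G$ is connected, then $\rho$ can be taken crystalline. One can prescribe $\rho\bmod G'$ to be any crystalline lift of $\bar\rho\bmod G'$.*

These lifts are potentially diagonalizable in every algebraic representation of $G$, by [BLGGT, Lemma 1.4.3].

Theorem A follows from a more precise result. For a standard parabolic $P=MU$ of $G^0$, put $\tilde P=N_G(P)$ and $\tilde M=N_{\tilde P}(M)$, so that $\tilde P=U\rtimes\tilde M$. An action of $\Gamma$ on a connected reductive group is *irreducible* if it preserves no proper parabolic. Write $\mathrm{ur}(t)$ for the unramified homomorphism sending Frobenius to $t$.

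**Theorem B.** *Let $\bar\rho:\Gamma\to\tilde P(k)$ have Levi part $\bar\rho_M$ acting irreducibly on $M_{\bar{\mathbb F}_p}$. Let $Z$ be the largest subtorus of $Z(M)\cap G'$ on which $\Gamma$ acts trivially. Let $\rho_M:\Gamma\to\tilde M(\mathcal O)$ be any lift of $\bar\rho_M$. Then $\bar\rho$ has a lift to $\tilde P(\bar{\mathbb Z}_p)$ with Levi part $\mathrm{ur}(t)\rho_M$, for some $t\in Z(\bar{\mathbb Z}_p)$ reducing to $1$.*

For example, every upper-triangular $\bar\rho$ has an upper-triangular lift whose diagonal agrees on inertia with any given lift of the diagonal of $\bar\rho$.

We give two applications.

**Theorem C.** *Let $G$ be the $L$-group of a tamely ramified connected reductive group $\mathbf H/F$. Let $\mathcal X$ be its Emerton–Gee stack, and put $N=\dim G^0/B$.*

1. *For every $p$, the stack $\mathcal X_{\rm red}$ is equidimensional of dimension $dN$.*
2. *Suppose that $\mathbf H$ is split of rank $n$ and semisimple rank $r$, that its derived group is simply connected, and that $p$ is good for $\mathbf H$. Then $\mathcal X_{\rm red}$ has exactly $q_F^r(q_F-1)^{n-r}$ geometric irreducible components. This is the number of Serre weights of $\mathbf H$.*

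**Corollary D.** *Let $G$ be connected and $p\gg_G0$. Let $K$ be totally real with $[K(\zeta_p):K]>a_G$, the constant of [FKP]. Every odd representation $\mathrm{Gal}_K\to G(\bar{\mathbb F}_p)$ that is absolutely irreducible over $K(\zeta_p)$ has a geometric lift.*

Indeed, fix the Teichmüller lift modulo $G'$. By [FKP, Theorem A], it suffices to find compatible local lifts that are regular de Rham above $p$. Theorem A supplies them above $p$. Elsewhere use [BCT, Theorem 1.1] and a central twist.

**Method.** As in [EG], we allow unramified twists of the Levi part. As in [PQ], we deduce flatness from a dimension bound. The new ingredient is the proof of that bound. Section 2 bounds the number of cocycles in $U(\mathbb F_q)$ by a sum of reciprocal character degrees. Sections 3 and 4 bound this sum.

**Conventions.** The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$. We use the topological finite generation of $\Gamma$, local duality, and the Euler characteristic formula [NSW, Ch. VII]. For a $\Gamma$-module $D$ of finite $p$-power order, they give
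$$
H^2(D)=D(-1)_\Gamma=\mathrm{Hom}_\Gamma(D,\mu_{p^\infty})^\vee,\qquad |Z^1(D)|=|D|^{d+1}|H^2(D)|. \tag{1}
$$
The symbol $\mathbb E$ denotes an average over a finite set. Implied constants are independent of $q$.

## 2. Counting cocycles by characters

Identify $\mu_{p^\infty}(\bar F)$ with $\mu_{p^\infty}(\mathbb C)$. Let $1\to U\to\mathcal E\to\Gamma\to1$ be a profinite extension, with $U$ a finite $p$-group. The formula
$$(g\chi)(u)=\chi\big((g^{-1}ug)^{\varepsilon(g)}\big)$$
defines an action of $\mathcal E$ on the set $\mathrm{Irr}(U)$ of irreducible complex characters. It factors through $\Gamma$. Throughout, $\mathrm{Irr}(U)^\Gamma$ refers to this twisted action.

**Proposition 2.1.** *If $\Gamma$ acts on a finite $p$-group $U$, then*
$$|Z^1(\Gamma,U)|\le |U|^{d+1}\sum_{\chi\in\mathrm{Irr}(U)^\Gamma}\chi(1)^{-d}.$$

This is a twisted analogue of the formulas of Frobenius for surface groups and of Yamagishi [Y] for Demushkin groups.

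*Proof.* We prove a stronger statement. Let $\mathcal E$ be any extension as above. Let $A\subset U$ be abelian and normal in $\mathcal E$, and let $\psi:A\to\mu_{p^\infty}$ be an $\mathcal E$-equivariant homomorphism.

A homomorphic section $s$ of $\mathcal E/A\to\Gamma$ defines, by pullback, a class $o(s)\in H^2(\Gamma,A)$. Put
$$e_\psi(s)=\exp\big(2\pi i\,\mathrm{inv}\,\psi_*o(s)\big),\qquad \Sigma(\mathcal E,A,\psi)=[U:A]^{-d-1}\sum_s e_\psi(s).$$
We claim that
$$|\Sigma(\mathcal E,A,\psi)|\le\sum_{\chi\in\mathrm{Irr}(U\mid\psi)^\Gamma}\chi(1)^{-d}, \tag{2}$$
where $\mathrm{Irr}(U\mid\psi)$ is the set of characters lying over $\psi$. The proposition is the case $\mathcal E=U\rtimes\Gamma$, $A=1$.

We induct on $[U:A]$. If $A=U$, both sides are $1$. Otherwise, after dividing by $\ker\psi$, we may assume that $\psi$ is injective. Then $A$ is central in $U$. Choose a minimal nontrivial normal subgroup $D=A_1/A$ of $\mathcal E/A$ inside $Z(U/A)$.

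*Case 1: $A_1$ is abelian.* Let $X$ be the set of characters of $A_1$ extending $\psi$. For each section $\bar s$ of $\mathcal E/A_1$, we claim that
$$\sum_{s\mapsto\bar s}e_\psi(s)=|D|^{d+1}\sum_{x\in X^{\bar s(\Gamma)}}e_x(\bar s). \tag{3}$$
Let $\Gamma$ act through $\bar s$, and consider the exact sequence
$$H^1(D)\to H^2(A)\xrightarrow{\ \iota\ }H^2(A_1)\to H^2(D)\to0.$$
Lifts $s$ exist exactly when $o(\bar s)\in\operatorname{im}\iota$. They then form a $Z^1(D)$-torsor, and $o(s)$ is equidistributed in $\iota^{-1}(o(\bar s))$. By duality, $X^{\bar s(\Gamma)}$ is the set of characters of $H^2(A_1)$ whose pullback to $H^2(A)$ is given by $\psi$.

Thus both sides of (3) vanish unless $o(\bar s)\in\operatorname{im}\iota$ and $\psi$ kills $\ker\iota$. In that case they equal $|Z^1(D)|e_\psi(s)$ and $|D|^{d+1}|H^2(D)|e_\psi(s)$. These agree by (1).

Summing (3) over $\bar s$ gives
$$\Sigma(\mathcal E,A,\psi)=\sum_x[U:U_x]^{-d-1}\,\Sigma(\mathcal E_x,A_1,x).$$
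Here subscripts denote stabilisers, and the sum is over those $x\in X$ for which $\mathcal E_x$ surjects onto $\Gamma$.

By Clifford theory, induction is an $\mathcal E_x$-equivariant bijection $\mathrm{Irr}(U_x\mid x)\to\mathrm{Irr}(U\mid x)$. It multiplies degrees by $[U:U_x]$, and each induced character lies over exactly $[U:U_x]$ elements of $X$. The induction hypothesis now gives (2).

*Case 2: $A_1$ is not abelian.* By minimality, the commutator pairing $D\times D\to\mu_{p^\infty}$ is perfect. Hence $U/A=D\times U'/A$, where $U'=C_U(A_1)$.

We may assume that a section $s_0$ exists. Let $\mathcal E'$ be the preimage of $(U'/A)s_0(\Gamma)$. Every section is uniquely $bs'$, with $b\in Z^1(D)$ and $s'$ a section of $\mathcal E'/A$. Since $U'$ centralises $A_1$, we have $e_\psi(bs')=Q(b)e_\psi(s')$, where $Q(b)=\exp(2\pi i\,\mathrm{inv}\,\psi_*\delta b)$ and $\delta$ is the coboundary for $1\to A\to A_1\to D\to1$.

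The function $Q$ factors through $H^1(D)$. Multiplying cochain lifts of $b$ and $b'$ shows that $Q(b+b')/Q(b)Q(b')$ is the cup-product pairing, up to inversion. This pairing is perfect, so $|\sum_{H^1(D)}Q|^2=|H^1(D)|$. Self-duality of $D$ gives $|H^1(D)|=|D|^d|H^0(D)|^2$. There are $|D|/|H^0(D)|$ coboundaries. Therefore
$$|\Sigma(\mathcal E,A,\psi)|=|D|^{-d/2}\,|\Sigma(\mathcal E',A,\psi)|.$$
The group $A_1$ has a unique irreducible character over $\psi$, of degree $|D|^{1/2}$. Tensoring with it gives an equivariant bijection $\mathrm{Irr}(U'\mid\psi)\to\mathrm{Irr}(U\mid\psi)$. Again (2) follows by induction. ∎

## 3. Character degrees of unipotent radicals

**Lemma 3.1.** *Let $U$ be a normal subgroup of a finite group, and let $C=hU$ be a coset. Let $\mathrm{Irr}(U)^h$ be the set of characters fixed by conjugation by $h$. Then*
$$\sum_{\chi\in\mathrm{Irr}(U)^h}\frac1{\chi(1)}\le\Big(\mathbb E_{y\in C}\,|C_U(y)|^{1/2}\Big)^2.$$

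*Proof.* Put $c(y)=|C_U(y)|$ and $\kappa=\mathbb E_C\,c^{1/2}$. Each $\chi\in\mathrm{Irr}(U)^h$ extends to a character $\tilde\chi$ of $\langle h,U\rangle$. For $y\in C$ we have
$$\mathbb E_C|\tilde\chi|^2=1,\qquad \sum_\chi|\tilde\chi(y)|^2=c(y),\qquad \mathbb E_{z\in C}\,\chi([y,z])=\frac{|\tilde\chi(y)|^2}{\chi(1)}. \tag{4}$$
The first identity is Schur orthogonality. The second computes the trace of conjugation by $y$ on $\mathbb C[U]$. The third follows by averaging the $U$-conjugates of $y$ and applying Schur's lemma.

Put $a_\chi=\mathbb E_C(|\tilde\chi|^2c^{1/4})$. Jensen's inequality and (4) give
$$\sum_\chi a_\chi^{-2}\le\sum_\chi\mathbb E_C\big(|\tilde\chi|^2c^{-1/2}\big)=\kappa. \tag{5}$$

For $u\in U$, let $n(u)$ be the sum of $c(y)^{1/4}$ over all $(y,z)\in C^2$ with $[y,z]=u$. By (4), $\langle n,\bar\chi\rangle=|U|a_\chi/\chi(1)$. Bessel's inequality gives
$$|U|^3\sum_\chi\frac{a_\chi^2}{\chi(1)^2}\le\sum_{[y,z]=[y',z']}c(y)^{1/4}c(y')^{1/4}\le\sum_{[y,z]=[y',z']}\Big(\frac{c(y)c(z)}{c(z')}\Big)^{1/2}.$$
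The second inequality is the arithmetic–geometric mean inequality, combined with the symmetry $(y,z)\leftrightarrow(y',z')$.

For fixed $y,z,z'$ there are at most $c(z')$ choices of $y'\in C$. So the last sum is at most $|U|^3\kappa^3$, and $\sum a_\chi^2/\chi(1)^2\le\kappa^3$. Combining this with (5) by Cauchy–Schwarz gives $\sum1/\chi(1)\le\kappa^2$. ∎

**Theorem 3.2.** *Let $P=MU$ be a standard parabolic of a split connected reductive group $\mathbf G/\mathbb F_p$. As $q$ ranges over the powers of $p$,*
$$\sum_{\chi\in\mathrm{Irr}(U(\mathbb F_q))/M(\mathbb F_q)}\frac1{\chi(1)}=O(1).$$

*Proof.* For $g\in\mathbf G(\mathbb F_q)$, let $f(g)$ be the square root of the number of unipotent elements of $\mathbf G(\mathbb F_q)$ commuting with $g$. By Burnside's lemma, $\|f\|^2=\mathbb E f^2$ is the number of unipotent classes of $\mathbf G(\mathbb F_q)$. This is $O(1)$, by the finiteness of the number of geometric unipotent classes [Lu] and Lang's theorem.

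Let ${}^*\!Rf(m)=\mathbb E_{u\in U(\mathbb F_q)}f(mu)$ be the Harish-Chandra restriction of $f$. By Burnside's lemma and Lemma 3.1, the sum in the theorem is
$$\mathbb E_{m\in M(\mathbb F_q)}\sum_{\chi\in\mathrm{Irr}(U(\mathbb F_q))^m}\chi(1)^{-1}\le\|{}^*\!Rf\|^2.$$

It remains to bound the operator norm of ${}^*\!R$, or equivalently of its adjoint $R_M^{\mathbf G}$. We use Harish-Chandra theory [DM]. Let $W$ be the Weyl group. In the bases of irreducible characters, $R_M^{\mathbf G}$ has nonnegative entries. It is block diagonal, with one block for each Harish-Chandra series of $\mathbf G$. Each block involves at most $|W|$ series of $M$. For the series of $M$ attached to a cuspidal pair $(L,\sigma)$, positivity gives
$$\sum_{\theta\text{ in the series}}\|R_M^{\mathbf G}\theta\|^2\le\|R_L^{\mathbf G}\sigma\|^2\le|W|.$$
So each block has Hilbert–Schmidt norm at most $|W|$. ∎

## 4. The dimension bound

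In this section, algebraic groups are reduced groups over $\bar{\mathbb F}_p$. The group $\Gamma$ acts by algebraic automorphisms through a finite quotient. We use two standard results.

- **Borel–Tits** [BT, 3.1]. A finite or connected unipotent subgroup of a connected reductive group lies in the unipotent radical of a canonically associated parabolic. Hence an irreducible action preserves no nontrivial such subgroup, and every stable connected subgroup is reductive.
- **Steinberg** [St, 7.2, 10.12]. An automorphism of a connected linear group preserves a Borel subgroup. If it has finitely many fixed points, the group is solvable.

The following lemma extends an argument of [L1].

**Lemma 4.1.** *Let $\Gamma$ act irreducibly on a connected reductive group $M$. Then $(M^I)^0$ is a torus, its centraliser is a maximal torus, and $(M^\Gamma)^0$ is a central torus.*

*Proof.* Frobenius preserves a Borel of $S=(M^I)^0$. Its unipotent radical is $\Gamma$-stable, hence trivial. So $S$ is a torus. A cocharacter of $(M^\Gamma)^0\subset S$ defines a $\Gamma$-stable parabolic, and is therefore central.

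Let $L$ be the derived group of $C_M(S)$. Then $L^I$ is finite. Suppose $L\neq1$. Over a large finite field, the number of Borels of $L$ is $1$ modulo $p$. So wild inertia $I^w$ preserves one. The $p$-torsion in the centre of its unipotent radical is an infinite $\mathbb F_p$-vector space. A finite $p$-group has infinitely many fixed vectors in such a space.

Thus $(L^{I^w})^0$ contains an infinite unipotent subgroup. It is $\Gamma$-stable, hence reductive, and so it is not solvable. But $I$ acts on it through a cyclic group with finitely many fixed points. This contradicts Steinberg's theorem. ∎

The next argument is in the spirit of the counting of regular elements in [LP].

**Lemma 4.2.** *Let $H\subset\mathrm{GL}_n(\bar{\mathbb F}_p)$ be finite. Let $\Omega\subset H$ be a union of conjugacy classes with a common characteristic polynomial. Assume one of the following.*

1. *The elements of $\Omega$ are semisimple. In this case put $J=1$.*
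2. *For each $g\in\Omega$, the group $C_H(g)$ has a subgroup of order prime to $p$ and index at most $J$.*

*Then $\Omega$ consists of at most $C_nJ$ classes, where $C_n$ depends only on $n$.*

*Proof.* Let $A_g$ be $C_H(g)$ in case 1, and the given subgroup in case 2. Call $a\in A_g$ *separating* if the restrictions of $ga$ to distinct generalised eigenspaces of $g$ have disjoint spectra.

This is the nonvanishing of a product $f(a)$ of resultants. The polynomial $f$ has degree at most $n^2$, and $f(1)\ne0$. Its translates span a space of functions on $A_g$ of dimension at most $D_n=\binom{2n^2}{n^2}$. Choose a basis consisting of translates. Their supports cover $A_g$, so at least $|A_g|/D_n$ elements are separating.

If $a$ is separating, then $x=ga$ determines $g$ up to $n^n$ choices. Indeed, the semisimple part $g_s$ acts on each generalised eigenspace of $x$ by one of at most $n$ known scalars. The unipotent part $g_u$ is $1$ in case 1 and $x_u$ in case 2. So the number of classes is
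$$|H|^{-1}\sum_{g\in\Omega}|C_H(g)|\le JD_nn^n.\qquad∎$$

**Proposition 4.3.** *Let $\Gamma$ act on a connected reductive group $\mathbf G$, preserving a parabolic $P=MU$ and its Levi subgroup $M$. Suppose the action on $M$ is irreducible, and put $z=\dim(M/Z(\mathbf G))^\Gamma$. As $\mathbb F_q$ ranges over the extensions of a sufficiently large finite field,*
$$|Z^1(\Gamma,U(\mathbb F_q))|=O\big(q^{(d+1)\dim U+z}\big).$$

*Proof.* We may assume that $\mathbf G$ is adjoint. By Proposition 2.1 it suffices to prove
$$\sum_{\chi\in\mathrm{Irr}(U(\mathbb F_q))^\Gamma}\chi(1)^{-1}=O(q^z). \tag{6}$$

*Step 1: reduction to simple groups.* Choose one simple factor $\mathbf G_i$ in each $\Gamma$-orbit, with stabiliser $\Gamma_i$. Then $\Gamma_i$ acts irreducibly on $M_i$, and $z=\sum\dim M_i^{\Gamma_i}$. A $\Gamma$-fixed $\chi$ is determined by its $\Gamma_i$-fixed factors $\chi_i$, and $\chi(1)\ge\prod\chi_i(1)$. So we may assume that $\mathbf G$ is simple, and also that $P\ne\mathbf G$.

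Let $r:\Gamma\to\mathrm{Aut}(\mathbf G)$ be the action. The group $r(I^w)\cap\mathbf G$ is a $\Gamma$-stable $p$-subgroup of $M$, so it is trivial. Thus $r(I^w)$ embeds in $\mathrm{Out}(\mathbf G)\subset S_3$. We can therefore write $r(I)=\langle\theta\rangle\rtimes\langle\tau\rangle$, where $\theta^p=1$ and $\tau$ has order prime to $p$.

*Step 2: some $g\in r(\Gamma)$ has unipotent part $\theta$, and $C_M(g)^0$ is a torus.* If $\tau$ commutes with $\theta$, take $g=\theta\tau$ and apply Lemma 4.1.

Otherwise $p=3$, $\mathbf G$ has type $D_4$, and $\theta$ induces triality. The adjoint group of $M$ is $1$, $\mathrm{PGL}_2$, or $\mathrm{PGL}_2^3$ with cyclically permuted factors. So the $\Gamma$-stable reductive group $L=(M^\theta)^0$ has semisimple rank at most one. If $L$ is a torus, take $g=\theta$.

If not, the image of $\Gamma$ in $\mathrm{Aut}(L_{\rm ad})=\mathrm{PGL}_2$ lies in no Borel. It therefore has no $3$-subgroup of index at most two. The centraliser of $\theta$ has index at most two in $r(\Gamma)$. Hence it contains an element $h$ of order prime to $3$ acting nontrivially on $L_{\rm ad}$. Take $g=\theta h$.

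*Step 3: counting conjugates.* Let $H\subset M\,r(\Gamma)$ be any finite subgroup. We claim that the number of $M\,r(\Gamma)$-conjugates $r'$ of $r$ with image in $H$ is $O(|H|)$, uniformly in $H$.

Write $g',\theta',\tau'$ for the corresponding elements of $r'(\Gamma)$. By Step 2 and Lemma 4.2(2), the $g'$ lie in $O(1)$ classes of $H$. So do their unipotent parts $\theta'$. For fixed $\theta'$, Lemma 4.2(1) puts the $\tau'$ in $O(1)$ classes of $N_H(\langle\theta'\rangle)$. This group contains $C_H(\theta')$ with index at most $p-1$.

Thus the restrictions $r'|_I$ form $O(1)$ orbits under $H$. Given $r'|_I$, the image of Frobenius lies in a single coset of $C_H(r'(I))$. The claim follows.

*Step 4.* Let $\chi$ be $\Gamma$-fixed, with stabiliser $H_0\subset M(\mathbb F_q)$. Then $r(\Gamma)$ normalises $H_0$. Put $H=H_0\,r(\Gamma)$.

If $x\in M(\mathbb F_q)$ and $x\chi$ is $\Gamma$-fixed, then $x^{-1}rx$ has image in $H$. By Step 3 there are $O(|H|\cdot|M(\mathbb F_q)^\Gamma|)=O(|H_0|q^z)$ such $x$. So each $M(\mathbb F_q)$-orbit contains $O(q^z)$ fixed characters. Theorem 3.2 gives (6). ∎

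## 5. Proof of Theorem B

Let $\lambda$ be the sum of the coroots of the roots in $U$. It is a cocharacter of $Z$, and its weights on $\mathfrak u=\operatorname{Lie}U$ are positive. Put $z=\dim Z$, where dimensions of $\mathcal O$-groups are relative.

Let $(\Lambda,\mathfrak m)$ be the completed local ring of $Z$ at $1\in Z(k)$, a power series ring in $z$ variables over $\mathcal O$. Let $t\in Z(\Lambda)$ be the universal point. We let $\Gamma$ act on $U_\Lambda$ through $\mathrm{ur}(t)\rho_M$.

### The ring of cocycles

Choose $g$ topological generators of $\Gamma$. On $\Lambda/\mathfrak m^n$-algebras $A$, the functor $A\mapsto Z^1(\Gamma,U(A))$ is a closed subscheme of $U^g$. Indeed, $U(A)$ is nilpotent of finite exponent, hence locally finite. So any $g$-tuple defines a cocycle on the free profinite group, and the relations of $\Gamma$ impose closed conditions.

These subschemes are compatible as $n$ varies, and they are stable under conjugation by $Z$. The cocharacter $\lambda$ grades their coordinate rings, with finite pieces. Taking inverse limits degree by degree gives a graded quotient
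$$R=\bigoplus_{j\ge0}R_j$$
of $\Lambda[U^g]$, with $R_0=\Lambda$ and a compatible $Z$-action. Each $R/\mathfrak m^nR$ represents the cocycle functor.

**Lemma 5.1.** $\dim R/\varpi\le z+(d+1)\dim U$.

*Proof.* Let $\mathfrak p\ni\varpi$ be a prime of $\Lambda$. Put $A=\Lambda/\mathfrak p$ and $K=\operatorname{Frac}A$. By the dimension inequality for algebras of finite type, it suffices to show
$$\dim A+\dim(R\otimes_\Lambda K)\le z+(d+1)\dim U. \tag{7}$$

Put $L=\{\alpha\in X^*(Z):\alpha(t)=1\text{ in }A\}$. This sublattice is saturated, because $1+\mathfrak mA$ is torsion-free. Let $S\subset Z$ be the subtorus with character group $X^*(Z)/L$. Then $t\in S(A)$, so
$$\dim A\le\dim S. \tag{8}$$

Decompose $Q=R_+/R_+^2$ into $Z$-weight spaces $Q_\alpha$. We index them so that, for every $\Lambda$-module $Y$ of finite length,
$$\mathrm{Hom}_\Lambda(Q_\alpha,Y)=Z^1(\Gamma,\mathfrak u_\alpha\otimes_{\mathcal O}Y).$$
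We claim that
$$\dim_K(Q_\alpha\otimes K)=(d+1)\operatorname{rk}\mathfrak u_\alpha\qquad(\alpha\notin L). \tag{9}$$

Let $\phi$ be the action of a Frobenius lift on $(\mathfrak u_\alpha\otimes k)(-1)$ through $\bar\rho_M$. The element $\Delta=\det(\alpha(t)\phi-1)\in A$ is nonzero, because $\alpha(t)$ is transcendental over $k$.

Take $Y$ to be the Pontryagin dual of $A/\mathfrak m^n$, and let $\ell_n$ be its length. By (1), $H^2(\mathfrak u_\alpha\otimes Y)$ is a quotient of $\mathfrak u_\alpha\otimes Y/\Delta Y$. The length of $Y/\Delta Y$ equals that of $A/(\mathfrak m^n,\Delta)$, which is $o(\ell_n)$. By (1) again, $Q_\alpha\otimes A/\mathfrak m^n$ has length $((d+1)\operatorname{rk}\mathfrak u_\alpha+o(1))\ell_n$. Comparing Hilbert–Samuel multiplicities proves (9).

By the graded Nakayama lemma, $R\otimes K$ is generated by weight vectors lifting a basis of $Q\otimes K$. By (9), exactly $(d+1)(\dim U-\dim U^S)$ of these have weight outside $L$. Setting them to zero cuts out the $S$-fixed subscheme, which parametrises cocycles in $U^S=C_U(S)$.

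Over each $A/\mathfrak m^n$, the element $t$ acts trivially on $U^S$. Passing to the limit in each degree, the fixed subscheme is the base change of the $k$-scheme $Z^1(\Gamma,U^S_k)$ defined by $\bar\rho_M$. Krull's height theorem, applied at the vertex of the cone, gives
$$\dim(R\otimes K)\le\dim Z^1(\Gamma,U^S_k)+(d+1)(\dim U-\dim U^S). \tag{10}$$

Apply Proposition 4.3 to $C_{G'}(S)$ and its parabolic $(M\cap G')U^S$. The torus $S$ is central in this group. So Lemma 4.1 shows that the integer called $z$ in that proposition is at most our $z-\dim S$. The Lang–Weil estimate gives
$$\dim Z^1(\Gamma,U^S_k)\le(d+1)\dim U^S+z-\dim S.$$
Together with (8) and (10), this proves (7). ∎

### Flatness

Let $\hat R$ be the completion of $R$ at $\mathfrak m+R_+$. It represents deformations of the trivial cocycle over $\Lambda$. Since $U$ is smooth, Mazur's obstruction argument [Ma, §1.6] gives a presentation
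$$\hat R\cong\Lambda[[x_1,\dots,x_a]]/(f_1,\dots,f_b),\qquad a=\dim Z^1(\mathfrak u_k),\quad b=\dim H^2(\mathfrak u_k).$$
By (1), $a-b=(d+1)\dim U$. Lemma 5.1 therefore shows that $f_1,\dots,f_b,\varpi$ is a regular sequence. So $\hat R$ is $\mathcal O$-flat. Since $R$ embeds in $\hat R=\prod_jR_j$, the ring $R$ is also $\mathcal O$-flat.

Write $\bar\rho=\bar c\,\bar\rho_M$. The cocycle $\bar c$ is a $k$-point of $R$ above $\mathfrak m$. The completed local ring at this point is $\mathcal O$-flat, so it has a local homomorphism to the integers of a finite extension of $\operatorname{Frac}\mathcal O$. This gives $t\equiv1$ and a cocycle $c$ lifting $\bar c$. The required lift is $c\cdot\mathrm{ur}(t)\rho_M$. ∎

## 6. Proof of Theorem A

Choose a minimal parabolic normalised by $\bar\rho$. After conjugation it is a standard parabolic $P=MU$, and $\bar\rho_M$ acts irreducibly on $M$. By Lemma 4.1, after a further conjugation $T$ is the centraliser of $(M^I)^0$ in the special fibre of $M$. Thus $\bar\rho_M$ takes values in $\tilde T=N_{\tilde M}(T)$.

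In case (2) we also have $\bar\rho_M(I)\subset T$. Indeed, the image of wild inertia is a stable $p$-subgroup of $M$, so it is trivial. Then $\bar\rho_M(I)$ is generated by a semisimple element $\tau\in M$, and $\tau\in C_M(\tau)^0=T$.

We treat both cases together. Call a finite Galois extension $F'/F$ *allowed* if $\bar\rho_M(\Gamma_{F'})\subset T$ and, in case (2), $F'/F$ is unramified. Call a representation or torus-valued cocycle *good* if it is crystalline over some allowed extension. In case (2), good representations are crystalline.

### Lifting the Levi part

Put $T'=T\cap G'$ and $C=T/T'=G^0/G'$. The group $\Gamma$ acts on these tori through a finite quotient.

We will use that $H^2(\Gamma,D)=0$ for a divisible torsion module $D$ on which $\Gamma$ acts through a finite quotient. Indeed, each primary part of $H^2(\Gamma,D)=D(-1)_\Gamma$ is divisible. It also has finite exponent, because every $\ell$-adic cyclotomic character has infinite image.

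**(a) Prescribing weights.** Let $F'$ be allowed. Lubin–Tate and unramified characters give crystalline characters $\psi:\Gamma_{F'}\to T(\bar{\mathbb Z}_p)$ with arbitrary Hodge–Tate cocharacters. They also give ones with arbitrary reduction.

The corestriction of $\psi$ is good, since it restricts to the product of the conjugates of $\psi$. Choose one embedding of $F'$ above each embedding of $F$. The weights of a cocycle on $\Gamma$ are determined by its weights at these embeddings. Taking $\psi$ to have weight zero at the other embeddings, we can prescribe those weights arbitrarily. The same holds for $T'$.

**(b) Every cocycle in $T(\bar{\mathbb F}_p)$ or $T'(\bar{\mathbb F}_p)$ has a good lift in the same torus.** The norm map $\mathrm{Ind}_{\Gamma_{F'}}^\Gamma T(\bar{\mathbb F}_p)\to T(\bar{\mathbb F}_p)$ is surjective with divisible kernel. So corestriction is surjective on $H^1$. Now use (a), and note that coboundaries lift. The argument for $T'$ is identical.

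**(c) $\bar\rho_M$ has a good lift $\rho_0$ in $\tilde T$.** In case (2), lift the image of a Frobenius element to $n\in\tilde T(\bar{\mathbb Z}_p)$. Then $\bar\rho_M$ differs from $\mathrm{ur}(\bar n)$ by a $T$-valued cocycle, to which (b) applies.

In case (1), the group $\tilde T(\bar{\mathbb Z}_p)/T(\bar{\mathbb Z}_p)_{\rm tors}$ is an extension of a finite group by a uniquely divisible group, so it splits. The preimage of a splitting surjects onto $\tilde T(\bar{\mathbb F}_p)$ with divisible kernel $T(\bar{\mathbb Z}_p)[p^\infty]$. The vanishing of $H^2$ gives a lift with finite image.

**(d) Every good cocycle $a$ in $C$ has a good lift to $T$.** Since $X_*(T)\to X_*(C)$ is surjective, (a) reduces us to the case where $a$ has weight zero. In case (2), $a$ is then unramified, and we lift its value at Frobenius.

In case (1), $a$ takes finitely many values on inertia. Lift it to a continuous cochain in the maximal central torus of $G^0$, which is isogenous to $C$. The coboundary takes values in a finite subgroup of $T'$. We correct the cochain using $H^2(\Gamma,T'(\bar{\mathbb Z}_p)_{\rm tors})=0$. The resulting cocycle takes finitely many values on inertia, so it is good.

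Now let $\nu$ be the prescribed lift modulo $G'$. If none is prescribed, take $\nu=\rho_0\bmod G'$. De Rham characters are potentially crystalline, so $\nu$ differs from $\rho_0\bmod G'$ by a good cocycle with trivial reduction. Lift this cocycle by (d). The reduction of the lift is $T'$-valued, and we cancel it by (b). We obtain a good lift of $\bar\rho_M$ equal to $\nu$ modulo $G'$.

By (a) there is a good $T'$-valued cocycle whose weights are regular for $G^0$. Twist by a large power of it with trivial reduction. This gives a good regular lift $\rho_1:\Gamma\to\tilde T(\bar{\mathbb Z}_p)$ of $\bar\rho_M$, still equal to $\nu$ modulo $G'$.

### Lifting $\bar\rho$

Put $\rho_M=\lambda(\varepsilon^m)\rho_1$, where $m$ is a large multiple of $p-1$. This lift is still regular. Theorem B gives a lift $\rho$ of $\bar\rho$ with Levi part $\mathrm{ur}(t)\rho_M$. Since $Z$ and $U$ lie in $G'$, we have $\rho\bmod G'=\nu$.

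Choose an allowed $F'$ over which $\rho_1$ is crystalline. Then $\rho(\Gamma_{F'})\subset TU\subset B$. Filter a faithful representation $V$ of $G_{\bar{\mathbb Q}_p}$ by the subspaces $V_{\ge j}$ of $\lambda$-weight at least $j$. Over $F'$, the piece $\mathrm{gr}_jV$ is crystalline with weights $mj+O(1)$, where the error is independent of $m$ and $t$.

If $W$ is crystalline with all weights at least $2$, then $H^1_f(F',W)=H^1(F',W)$. Indeed, $H^0$ and $H^2$ vanish, and the Bloch–Kato and Euler characteristic formulas give both spaces dimension $[F':\mathbb Q_p]\dim W$.

Apply this successively to $W=\mathrm{Hom}(\mathrm{gr}_jV,V_{>j})$. It shows that $\rho|_{\Gamma_{F'}}$ is crystalline. Finally, $\rho$ and its Levi part have the same weights in every algebraic representation of $G^0$, so $\rho$ is regular. ∎

## 7. Proof of Theorem C

Fix an embedding $G\hookrightarrow\mathrm{GL}_m$. We use the following known results.

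- The map $\mathcal X\to\mathcal X_{\mathrm{GL}_m}$ is representable by algebraic stacks of finite presentation [L5, Theorem 1.1]. Hence, by [EG], $\mathcal X_{\rm red}$ is algebraic of finite type.
- For a finite local coefficient ring $A$, the groupoid $\mathcal X(A)$ consists of the $L$-parameters $\Gamma\to G(A)$ modulo $G^0(A)$. This is Fontaine's equivalence; see [Mi]. In particular, lifting rings are versal rings.
- The potentially crystalline closed substacks of $\mathcal X_{\mathrm{GL}_m}$ have algebraic special fibres of finite type. Their versal rings are the potentially crystalline lifting rings [EG, §4.8].
- A nonzero $G$-valued potentially crystalline lifting ring of regular Hodge type is $\mathcal O$-flat of dimension $1+\dim G+dN$ [BG, Theorem A].

We count $\mathbb F_q$-points with weight $1/|\mathrm{Aut}|$, over the extensions of a sufficiently large finite field. By Lang–Weil, $\#\mathcal X(\mathbb F_q)\sim c\,q^{\dim\mathcal X_{\rm red}}$, where $c$ is the number of top-dimensional geometric components.

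### Lower bound

Let $x\in\mathcal X(\bar{\mathbb F}_p)$. Theorem A gives a nonzero regular potentially crystalline lifting ring $R'$ at $x$. Let $\mathcal Y\subset\mathcal X$ be the preimage of the special fibre of the corresponding potentially crystalline stack for $\mathrm{GL}_m$.

Then $\mathcal Y$ is a closed algebraic substack. It cuts out a quotient $R_{\mathcal Y}$ of the lifting ring at $x$, and $R_{\mathcal Y}$ surjects onto $R'/\varpi$. As in the proof of [EG, Theorem 4.8.14],
$$\dim_x\mathcal Y=\dim R_{\mathcal Y}-\dim G\ge dN.$$
Since $x$ is arbitrary, every component of $\mathcal X_{\rm red}$ has dimension at least $dN$.

### Upper bound

For a standard parabolic $P=MU$, let $n_P(q)$ be the number of parameters into $\tilde P(\mathbb F_q)$ with tame Levi part, divided by $|P(\mathbb F_q)|$. We claim that
$$n_P(q)=O(q^{d\dim U}). \tag{11}$$

Fix $\chi\in\mathrm{Irr}(U(\mathbb F_q))$. A Levi part for which $\chi$ is $\Gamma$-fixed takes values in the stabiliser $H\subset\tilde M(\mathbb F_q)$ of the set of Galois conjugates of $\chi$. The exponent of $U(\mathbb F_q)$ is bounded, so $|H|=O(|M(\mathbb F_q)_\chi|)$.

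A tame inertia generator maps to a semisimple element conjugate to its $q_F$-th power. Only finitely many characteristic polynomials are possible, so by Lemma 4.2 it lies in one of $O(1)$ classes of $H$. Given this element, Frobenius lies in one coset of its centraliser. So there are $O(|H|)$ such Levi parts. Proposition 2.1 gives
$$n_P(q)=O\Big(q^{d\dim U}\sum_\chi\frac{|M(\mathbb F_q)_\chi|}{|M(\mathbb F_q)|}\,\chi(1)^{-1}\Big),$$
and Theorem 3.2 proves (11).

Apply Borel–Tits to the image of wild inertia. It shows that every parameter over $\mathbb F_q$ is $G^0(\mathbb F_q)$-conjugate to one counted by some $n_P(q)$. Hence $\#\mathcal X(\mathbb F_q)=O(q^{dN})$. This proves (1).

### Counting components

Assume the hypotheses of (2). A parameter into $B(\mathbb F_q)$ has a torus part $\psi$, and a cocycle $c_\alpha\in Z^1(\Gamma,\alpha\psi)$ for each simple root $\alpha$. Call it *nondegenerate* if every $c_\alpha$ is nonzero on wild inertia.

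By the Bruhat decomposition, a nondegenerate parameter lies in only one Borel. Every parameter not conjugate to a nondegenerate one is counted by some $n_P$ with $P\ne B$. Let $y(\psi)$ be the number of nondegenerate parameters with torus part $\psi$. Then (11) gives
$$\#\mathcal X(\mathbb F_q)=|B(\mathbb F_q)|^{-1}\sum_\psi y(\psi)+O(q^{dN-1}). \tag{12}$$

Filter the unipotent radical $U$ of $B$ by root height, with quotients $\mathfrak u_j=U_j/U_{j+1}$. Put $J(\psi)=\{\alpha\text{ simple}:\alpha\psi=\bar\varepsilon\}$.

The cocycle $c=(c_\alpha)$ lifts to $U/U_3$ exactly when $c_\alpha\cup c_\beta=0$ on each Dynkin edge with $(\alpha+\beta)\psi=\bar\varepsilon$. The Dynkin diagram is a forest. Choosing the $c_\alpha$ successively along it, each such edge imposes one nontrivial linear condition. So at most $|Z^1(\mathfrak u_1)|/|H^2(\mathfrak u_2)|$ nondegenerate $c$ lift.

This bound is an asymptotic equality if all these edges have both ends in $J(\psi)$. Indeed, the cocycles vanishing on wild inertia have codimension $d+\dim H^2(\alpha\psi)$ in $Z^1(\alpha\psi)$. This is always positive, and it is at least $2$ for $\alpha\in J(\psi)$.

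Now let $j\ge2$. Changing a cocycle in $U/U_{j+1}$ by $b\in Z^1(\mathfrak u_j)$ changes its lifting obstruction by $\pm[c\cup b]\in H^2(\mathfrak u_{j+1})$. We claim that this linear map of $b$ is surjective.

By duality, it suffices to show that an equivariant functional $U_j/U_{j+2}\to\mathbb F_q(1)$ kills $\mathfrak u_{j+1}$. Such a functional kills $[e,\mathfrak u_j]$ for every $e$ in the span of $c(I^w)$. For $q>r$, this span contains an $e$ with all simple-root coordinates nonzero. Since $p$ is good, $[e,\mathfrak u_j]=\mathfrak u_{j+1}$ [Sp, §2]. This proves the claim.

Each level $j\ge2$ therefore contributes a factor $|Z^1(\mathfrak u_j)|/|H^2(\mathfrak u_{j+1})|$. By (1) the product telescopes to
$$y(\psi)\le q^{(d+1)N+|J(\psi)|},$$
with asymptotic equality under the condition on edges above.

The simple roots extend to a basis of $X^*(T)$, because $\mathbf H$ has simply connected derived group. So for each set $J$ of simple roots there are $((q_F-1)(q-1))^{n-|J|}$ homomorphisms $\psi$ with $J(\psi)\supset J$. All but a proportion $O(1/q)$ have $J(\psi)=J$ and satisfy the condition on edges. By (12),
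$$\lim_q\frac{\#\mathcal X(\mathbb F_q)}{q^{dN}}=\sum_J(q_F-1)^{n-|J|}=q_F^r(q_F-1)^{n-r}.$$
By part (1), this counts all the components. ∎
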